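\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{On the generation problem for mapping class groups}
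\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of deciding whether finitely many mapping classes
generate the mapping class group $\Mod(\Sigma_g)$, or a subgroup of finite
index. We prove that both questions are undecidable in every genus $g \ge 2$.
For $g \ge 4$ they remain undecidable for collections of Dehn twists in which
every twist but one is fixed in advance, even though the fixed twists already
surject onto $\Sp_{2g}(\Z)$ and onto every finite quotient. The main tool is a
nonabelian form of the winding number obstruction that governs the monodromy of
plane curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g$ and let
$\Mod(\Sigma_g)$ be its mapping class group. Suppose that
$f_1, \dots, f_k \in \Mod(\Sigma_g)$ are given as words in a fixed finite
generating set. The {\em generation problem} asks whether
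\[
\langle f_1, \dots, f_k \rangle = \Mod(\Sigma_g),
\]
and the {\em finite-index problem} asks whether this subgroup has finite index.
This paper determines when these problems can be solved by an algorithm.

Both problems arise whenever one computes the monodromy of a family of curves.
There the $f_i$ are Dehn twists about vanishing cycles, and their action on
homology is described by Janssen's theory of vanishing lattices \cite{janssen}.
N.~Salter \cite{salter} showed that for plane curves homology is not enough. A
root of the canonical bundle gives a winding number function, in the sense of
Humphries--Johnson \cite{HJ}, which the monodromy must preserve. For quintics
he proved that there is no other constraint. This has grown into a set of
generation criteria \cite{toric, CS, BS}, all of which assume that the curves
meet in a controlled pattern. In the other direction, I.~Banerjee
\cite{banerjee} used the fundamental group of the ambient algebraic surface to
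produce monodromy groups of infinite index. It is natural to look for a
criterion that applies to every configuration.

Several decision problems for subgroups of $\Mod(\Sigma_g)$ have been settled;
see \cite[Section 3.3]{farb} for the program. The membership problem is
unsolvable for $g \ge 2$ by Mihailova's theorem on $F_2 \times F_2$
\cite{mihailova}, and I.~Kazachkov \cite{kazachkov} has recently found free
subgroups for which it is unsolvable. T.~Koberda \cite{koberda} and M.~Bridson
\cite{bridson} treated the isomorphism problem. C.~Miller \cite{miller} showed
that the generation problem is unsolvable for products of free groups. Unlike
the others, this last result does not pass to a larger group, since a subset of
a proper subgroup never generates. To our knowledge, the generation and
finite-index problems have been open for every $g \ge 2$.

\begin{maintheorem}\label{theorem:A}
For every $g \ge 2$, the generation problem and the finite-index problem for
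$\Mod(\Sigma_g)$ are unsolvable. More precisely, there is a recursive sequence
of finite subsets of bounded size, each generating either $\Mod(\Sigma_g)$ or a
subgroup of infinite index, such that no algorithm decides which case holds.
The same is true of $\Aut(F_n)$ and $\Out(F_n)$ for every $n \ge 3$.
\end{maintheorem}

The bound on $g$ is sharp: $\Mod(\Sigma_1) = \SL_2(\Z)$ is virtually free, so
both problems are solvable there. The theorem extends to surfaces of genus
$g \ge 2$ with punctures or boundary, and to all finite-index subgroups, such
as the spin mapping class groups (Remark \ref{remark:extensions}).

Our second theorem concerns the case that occurs in monodromy computations.

\begin{maintheorem}\label{theorem:B}
For every $g \ge 4$ there are nonseparating curves $a_1, \dots, a_k$ on
$\Sigma_g$ such that $\Gamma_0 = \langle T_{a_1}, \dots, T_{a_k} \rangle$ has
the following properties.
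\begin{enumerate}
\item No algorithm decides, for a given nonseparating curve $a$, whether
$\langle \Gamma_0, T_a \rangle$ equals $\Mod(\Sigma_g)$, or whether it has
finite index.
\item $\Gamma_0$ surjects onto every finite quotient of $\Mod(\Sigma_g)$, onto
$\Sp_{2g}(\Z)$, and onto the quotient of $\Mod(\Sigma_g)$ by each term of the
derived series of the Torelli group.
\end{enumerate}
\end{maintheorem}

In particular, one cannot decide from its vanishing cycles whether a
genus-$g$ Lefschetz fibration over the disk has surjective monodromy. By (2),
the difficulty is invisible to homology, to the Johnson filtration, and to all
$n$-spin structures. We do not know whether Theorem \ref{theorem:B} holds for
$g = 2$ or $3$.

For $g \ge 3$ the proofs follow the plan of \cite{salter}: bound the subgroup
from above by a twist-linear invariant, and then show that the invariant is the
only obstruction. We let the invariant take values in an arbitrary
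two-generator group $Q$ in place of $\Z/n\Z$. The upper bound that results is
essentially Banerjee's \cite{banerjee}. The new point is the lower bound.
Certain bounding pair maps act on a disk-pushing subgroup by inner
automorphisms, as the diagonal does in Mihailova's construction, and so
finitely many mapping classes carry out every deduction from the relators of
$Q$. When $Q$ is trivial, a device from \cite{salter} converts the resulting
pushes into Dehn twists. The whole group is thus generated exactly when $Q$ is
trivial, and this is undecidable. In genus $2$ there is no room for the
invariant, and we use a theorem of Clay--Mangahas--Margalit \cite{CMM} in its
place.

\para{Outline} Section \ref{section:winding} constructs the invariant. Section
\ref{section:mod} attaches a normal subgroup of a free group to each
sufficiently large subgroup of $\Mod(\Sigma_g)$. Section \ref{section:pres}
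supplies the presentations that we need, and Theorem \ref{theorem:A} is proved
in Section \ref{section:proofA}. Section \ref{section:config} rewrites the
construction in terms of Dehn twists, and Theorem \ref{theorem:B} is deduced in
Section \ref{section:proofB}.

\section{Doubled surfaces and nonabelian winding numbers}\label{section:winding}

We follow the conventions of \cite{FM}. A {\em curve} is a simple closed curve,
and $T_a$ is the Dehn twist about $a$. In this section and the next,
$g \ge 3$. We write $\Sigma = \Sigma_g$ and $G = \Mod(\Sigma)$.

\subsection{The model}
Let $X$ be a disk with $g$ holes arranged in a row. Denote the outer boundary
by $b_0$ and the boundaries of the holes by $b_1, \dots, b_g$, and set
$c = b_g$. We view $\Sigma$ as the double $X^+ \cup X^-$ of $X$. A bar denotes
the effect of the reflection exchanging $X^+$ and $X^-$. Each properly embedded
arc in $X$ doubles to a curve on $\Sigma$.

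Fix pairwise disjoint arcs in $X$ as follows. For $1 \le j \le g-1$, the arc
$\alpha_j$ joins $c$ to $b_j$, passing above the row of holes. The arc
$\alpha_0$ joins $c$ to $b_0$. If $g \ge 4$, the arc $\tau$ runs from $b_3$
straight down to $b_0$. Let $d$ be the double of $\alpha_0$ and let $v$ be the
double of $\tau$. For $1 \le j \le g-1$, let $e_j \subset X^+$ be the curve
cutting off a regular neighborhood of $b_j \cup \alpha_j \cup c$. Then
\begin{equation}\label{equation:int}
i(d, e_j) = 1, \qquad i(d, b_j) = 0 \qquad (1 \le j \le g-1).
\end{equation}

\subsection{The invariant}
Let $X_0$ be the pair of pants obtained from $X$ by filling in
$b_3, \dots, b_g$. Its fundamental group $F$, based in the disk that fills $c$,
is free of rank $2$. Folding $\Sigma$ onto $X$ defines a map
\[
\psi: \Sigma \to X_0 .
\]

\begin{definition}
For a normal subgroup $N \le F$, let $\rho_N: \pi_1(\Sigma) \to F/N$ be the
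homomorphism induced by $\psi$. It is defined up to conjugacy, and
$G[\rho_N] \le G$ denotes the stabilizer of its conjugacy class. A curve is
{\em $N$-admissible} if it lies in $\ker \rho_N$.
\end{definition}

All doubled arcs, and the curves $b_3, \dots, b_g$, are $N$-admissible for
every $N$. If $N \le N'$, then $G[\rho_N] \le G[\rho_{N'}]$. The next lemma
takes the place of twist-linearity; compare \cite[Section 3]{salter} and
\cite[Section 2]{banerjee}.

\begin{lemma}\label{lemma:TL}
The group $G[\rho_N]$ permutes the $N$-admissible curves and contains the Dehn
twist about each of them.
\end{lemma}

\begin{proof}
The first claim is clear. For the second, choose the basepoint off the
admissible curve $a$. The twist $T_a$ changes a loop by inserting a copy of
$a^{\pm 1}$ at each crossing with $a$, and this does not change its image under
$\rho_N$.
\end{proof}

\section{Subgroups of the mapping class group and normal subgroups of $F$}
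\label{section:mod}

\subsection{Generating by twists}
We use Humphries' theorem \cite[Section 4.4]{FM} in the following form. The
group $G$ is generated by the twists about $b_1, \dots, b_g$ and about the
doubles of $g+1$ standard arcs, joining $b_j$ to $b_{j+1}$ for $0 \le j < g$
and $b_0$ to $b_2$. All of these {\em Humphries curves} except $b_1$ and $b_2$
are admissible for every $N$.

The following device is taken from the proof of \cite[Lemma 6.1]{salter}. It
holds on any surface.

\begin{lemma}\label{lemma:isolate}
Let $a, e$ be curves with $i(a,e) = 1$, and let $h$ be a mapping class fixing
$a$. A subgroup that contains $T_a$ and $T_e h$ also contains $T_e$ and $h$.
\end{lemma}

\begin{proof}
By the braid relation, $T_a T_e h(a) = T_a T_e(a) = e$. So $T_a T_e h$
conjugates $T_a$ to $T_e$.
\end{proof}

\subsection{Pushing a hole}
Cut $\Sigma$ along $c$ and cap off with disks $D^+$ and $D^-$, attached to
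$X^+$ and $X^-$. Call the resulting closed surface $\Sigma'$. The map $\psi$
extends over $\Sigma'$, taking both disks to the disk that fills $c$.

Define $S \subset \Sigma'$ to be $X^+ \cup D^+$, together with a thin strip
around the copy of $\tau$ in $X^-$ if $g \ge 4$. The group $\pi_1(S)$, based in
$D^+$, is free on the following simple {\em basis loops}:
\begin{itemize}
\item for $1 \le j \le g-1$, a loop that follows $\alpha_j$ and encircles
$b_j$;
\item if $g \ge 4$, a loop that runs out to $v$, goes once around $v$, and
returns.
\end{itemize}
We call the first two {\em essential} and the others {\em inessential}. Under
$\psi$, the essential loops map to a basis of $F$ and the inessential loops map
to $1$.

Let $A$ be the fundamental group of the unit tangent bundle of $S$. We compose
loops in the order that makes pushing a homomorphism. Pushing $D^+$ around $S$
and regluing along $c$ then defines a homomorphism $A \to G$
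\cite[Section 4.2]{FM}. The class of the fiber maps to $T_c^{\pm 1}$. A simple
loop, suitably framed, maps to $T_e T_{e'}^{-1}$, where $e$ and $e'$ bound an
annular neighborhood of the loop containing $D^+$. Let
\[
\chi: A \to \pi_1(S) \to F
\]
be the surjection induced by $\psi$. Its kernel is normally generated in $A$ by
the fiber class and the pushes along the inessential basis loops.

\begin{lemma}\label{lemma:push}
Let $u \in A$. Then $\psi(u(d))$ is conjugate to $\chi(u)^{\pm 1}$. Moreover,
$u$ maps into $G[\rho_N]$ if and only if $\chi(u) \in N$.
\end{lemma}

\begin{proof}
Take the basepoint of $\Sigma$ in the interior of $X^- \setminus S$. A based
loop $\gamma$ transverse to $c$ is cut by $c$ into arcs in $\Sigma'$. The map
$u$ is the end of an isotopy of $\Sigma'$ that fixes $D^-$ and the basepoint,
and carries $D^+$ around a loop. Up to homotopy in $\Sigma'$, it therefore
changes each arc by attaching that loop at every endpoint lying on $D^+$. It
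follows that $\psi(u(\gamma))$ is obtained from $\psi(\gamma)$ by inserting
$\chi(u)^{\pm 1}$ at each crossing of $\gamma$ with $c$.

If $\chi(u) \in N$, this shows that $u$ preserves $\rho_N$. The curve $d$
crosses $c$ once and $\psi(d)$ is trivial, which gives the first claim. If
$\chi(u) \notin N$, then $u$ takes the admissible curve $d$ to a curve that is
not admissible, so $u$ does not preserve $\rho_N$.
\end{proof}

Taking $N = 1$ shows that $\chi(u)$ depends only on the image of $u$ in $G$.
From now on $A$ denotes this image. For $i = 1,2$, set
\[
u_i = T_{e_i} T_{b_i}^{-1} \in A, \qquad
\beta_i = T_{e_i} T_{\bar e_i}^{-1} = u_i \bar u_i,
\]
where $\bar u_i = T_{\bar e_i}^{-1} T_{b_i}$ is the mirror image of $u_i$. The
$u_i$ are the pushes along the essential basis loops, so $x = \chi(u_1)$ and
$y = \chi(u_2)$ form a basis of $F$. For $r \in F$, the element $r(u_1,u_2)$
of $A$ has image $r$ under $\chi$.

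\begin{lemma}\label{lemma:BP}
The bounding pair map $\beta_i$ lies in $G[\rho_N]$ for every $N$. It
normalizes $A$, and acts on $A$ as conjugation by $u_i$.
\end{lemma}

\begin{proof}
The map $\beta_i$ is the double of the twist $t$ of $X$ about $e_i$. Extending
$t$ to $X_0$, we have $\psi \circ \beta_i = t \circ \psi$. In $X_0$ the curve
$e_i$ is parallel to the boundary component $b_i$, so $t$ is freely homotopic
to the identity. This proves the first claim. The curves $\bar e_i$ and $b_i$
miss the interior of $S$, so $\bar u_i$ commutes with $A$. This proves the
second.
\end{proof}

\subsection{The invariant is the only obstruction}

\begin{definition}
Let $\Gamma_* \le G$ be the group generated by the following finite list: the
twists about $d$ and about the Humphries curves other than $b_1, b_2$; one push
along each inessential basis loop; and $\beta_1, \beta_2$.
\end{definition}

Note that $T_c \in \Gamma_*$. By Lemmas \ref{lemma:TL}, \ref{lemma:push} and
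\ref{lemma:BP}, we have $\Gamma_* \le G[\rho_N]$ for every $N$.

\begin{proposition}\label{proposition:main}
Let $\Gamma \le G$ be normalized by $\Gamma_*$. Then $\Gamma \cap A$ is normal
in $A$, and so
\[
N(\Gamma) = \chi(\Gamma \cap A)
\]
is normal in $F$. If $\Gamma$ contains $\Gamma_*$, the following also hold.
\begin{enumerate}
\item $\ker \chi \le \Gamma$, and $[G : \Gamma] \ge [F : N(\Gamma)]$.
\item If $\Gamma \le G[\rho_N]$, then $N(\Gamma) \le N$.
\item $\Gamma = G$ if and only if $N(\Gamma) = F$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $A$ is generated by $T_c$, the inessential pushes, and $u_1, u_2$.
All of these except the $u_i$ belong to $\Gamma_*$, and $u_i$ acts on $A$ in
the same way as $\beta_i \in \Gamma_*$. Hence $\Gamma \cap A$ is normal in $A$.

Now let $\Gamma_* \le \Gamma$. Then $\Gamma \cap A$ contains normal generators
for $\ker \chi$, so
\[
A/(\Gamma \cap A) \cong F/N(\Gamma).
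\]
This gives (1), and (2) follows from Lemma \ref{lemma:push}.

For (3), suppose that $N(\Gamma) = F$, so that $A \le \Gamma$. Then $\Gamma$
contains $T_d$ and $T_{e_i} T_{b_i}^{-1}$ for $i = 1,2$. By
\eqref{equation:int} and Lemma \ref{lemma:isolate}, it contains $T_{b_1}$ and
$T_{b_2}$. It now contains every Humphries generator, so $\Gamma = G$. The
converse is clear.
\end{proof}

\section{A family of presentations}\label{section:pres}

We need a version of the Adian--Rabin theorem \cite{adian, rabin} with some
additional control. The construction is a standard use of small cancellation
over free products, modeled on Schupp's \cite{schupp}.

Set $p = xy$ and $q = xy^{-1}$. Identify
$\Lambda = \langle x, y \mid x^2, y^3 \rangle$ with $\PSL_2(\Z)$ so that
\[
p = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
q = \begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}.
\]
Then $\Lambda$ acts on the Farey graph. The element $p$ normally generates
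$\Lambda$, and the commutator $pq$ normally generates $[\Lambda, \Lambda]$.

Fix a finitely presented group $E$ that has unsolvable word problem and no
nontrivial finite quotient. Such a group exists by the Novikov--Boone theorem,
because every finitely presented group embeds in one with no nontrivial finite
quotient \cite{controlled}. Fix a finite presentation of $E$ with nontrivial
generators $t_1, \dots, t_m$. The letter $w$ always denotes a word in the
$t_i$.

\begin{proposition}\label{proposition:pres}
Let $s \in \{p, pq\}$ and let $K \ge 100$ be an integer. There are a finite set
$\cR \subset F$ containing $x^2$ and $y^3$, and a computable function
$w \mapsto r_w \in F$, with the following properties. Let $N_0$ and $N_w$ be
the normal closures in $F$ of $\cR$ and $\cR \cup \{r_w\}$, and let $L_w$ be
the image of $N_w$ in $\Lambda$.
\begin{enumerate}
\item If $s = p$, then $F/N_0$ has no nontrivial finite quotient, and $N_w = F$
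whenever $w = 1$ in $E$.
\item If $s = pq$, then $L_w \le [\Lambda, \Lambda]$, with equality whenever
$w = 1$ in $E$.
\item If $w \ne 1$ in $E$, then $F/N_w$ is infinite, and each nontrivial
element of $L_w$ moves every vertex of the Farey graph a distance at least
$K/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define words
\[
W_i = \prod_{j = (i+2)K+1}^{(i+3)K} p^{6j+1} q, \qquad
V_n(z) = \prod_{j = nK+1}^{(n+1)K}
z\, p^{4j}\, z\, p^{-4j-1}\, z\, p^{-4j-2}\, z\, p^{4j+3}.
\]
In $\Lambda$ we have $W_i \in [\Lambda, \Lambda]$ and $V_n(1) = 1$. Consider
the quotient of $\Lambda * E = \Z/2\Z * \Z/3\Z * E$ by the relators
\begin{equation}\label{equation:relators}
t_i^{-1} W_i \quad (1 \le i \le m), \qquad V_1(t_1)\, s, \qquad V_3(w)\, s.
\end{equation}
Eliminate each $t_i$ by substituting $W_i$. The result is a finite presentation
on $x$ and $y$. Let $r_w$ be the relator coming from $V_3(w)s$, and let $\cR$
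consist of the others.

\para{Step 1: Claims (1) and (2)} If $w = 1$ in $E$, the last relator in
\eqref{equation:relators} says that $s = 1$. In a finite quotient of $F/N_0$
the image of $E$ is trivial, so the relator $V_1(t_1)s$ says that $s = 1$
there. If $s = pq$, then $\cR$ and $r_w$ map into $[\Lambda, \Lambda]$. Claims
(1) and (2) follow.

\para{Step 2: Small cancellation} Suppose that $w \ne 1$ in $E$, so that $w$ is
a single syllable in the free product. Divide each relator into
{\em segments} of the form $p^{6j+1}q$ or $z p^{\pm n}$, attaching $t_i^{-1}$
to the first segment and $s$ to the last. Each relator has at least $K$
segments, and their lengths differ by a factor of at most $3$. In
$t_i^{-1}W_i$ they differ by a factor of at most $2$.

A {\em run} is a maximal string of two or more equal syllables $y^{\pm 1}$
separated by single $x$'s. Each segment contains exactly one run, and no two
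runs in \eqref{equation:relators} have the same length. A run therefore
determines the relator in which it occurs and its position there, and its sign
distinguishes the relator from its inverse. Consequently a piece cannot contain
a run together with three further syllables on each side. A piece is thus no
longer than three of the longest segments of its relator, which is at most
$9/K$ of the length of the relator. So the symmetrization of
\eqref{equation:relators} satisfies $C'(1/6)$.

Under this condition the free factors embed in the quotient, and every
nontrivial element of the kernel contains more than half of a relator
\cite[Theorem V.9.3 and Corollary V.9.4]{LS}. In particular $E$ embeds in
$F/N_w$, which is therefore infinite.

\para{Step 3: Displacement} Let $h \in L_w$ be nontrivial. After conjugating we
may assume that $h$ is cyclically reduced. It has no syllable in $E$, so the
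half of a relator that it contains lies inside some $W_i^{\pm 1}$. After
inverting and cyclically permuting, $h$ is a positive word in $p$ and $q$ that
contains at least $K/4$ complete segments of $W_i$. Hence
$h = h_1 \cdots h_n$ with $n \ge K/4$, where each $h_j$ is a positive word
involving both $p$ and $q$.

Each matrix $h_j$ has positive entries, so it maps the interval $[0, \infty]$
into its interior. Apply the successive prefixes of the bi-infinite periodic
product of the $h_j$ to the Farey edge $\{0, \infty\}$. This gives an
$h$-invariant nested sequence of Farey edges with pairwise disjoint endpoints,
with $n$ edges in each period, converging at its two ends to the irrational
fixed points of $h$. Farey edges do not cross, so a path passing from one side
of such an edge to the other meets one of its endpoints. For any vertex $\xi$
it follows that the distance from $\xi$ to $h^k \xi$ is at least $kn - O(1)$ as
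$k \to \infty$. By the triangle inequality, $h$ moves $\xi$ a distance at least
$n$.
\end{proof}

\section{Proof of Theorem \ref{theorem:A}}\label{section:proofA}

In each case we compute from $w$ a generating set, of bounded size, for a
subgroup $\Gamma_w$. We show that $\Gamma_w$ is the whole group if $w = 1$ in
$E$ and has infinite index otherwise. The theorem then follows from the
unsolvability of the word problem in $E$.

\para{Step 1: Genus at least $3$} Apply Proposition \ref{proposition:pres} with
$s = p$, and set
\[
\Gamma_w = \big\langle \Gamma_*,\ r(u_1,u_2) \text{ for }
r \in \cR \cup \{r_w\} \big\rangle .
\]
The normal subgroup $N(\Gamma_w)$ contains $\cR \cup \{r_w\}$. By Lemma
\ref{lemma:push}, $\Gamma_w \le G[\rho_{N_w}]$. Proposition
\ref{proposition:main}(2) now gives $N(\Gamma_w) = N_w$. If $w = 1$, then
$N_w = F$, and $\Gamma_w = G$ by Proposition \ref{proposition:main}(3). If
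$w \ne 1$, then $[G : \Gamma_w] \ge [F : N_w] = \infty$.

\para{Step 2: Spinning families in genus $2$} Let $G = \Mod(\Sigma_2)$. We
need the following result.

\begin{theorem}[{Clay--Mangahas--Margalit \cite[Theorem 1.6]{CMM}}]
\label{theorem:CMM}
Let a group $G$ act on a set $\mathbb Y$. For each $\alpha \in \mathbb Y$, let
$d_\alpha$ be a nonnegative symmetric function on pairs in
$\mathbb Y \setminus \{\alpha\}$ that satisfies the triangle inequality. Assume
that this family is $G$-invariant, and that for some $\theta \ge 0$:
\begin{enumerate}[(i)]
\item $\min\{d_\alpha(\beta,\gamma), d_\beta(\alpha,\gamma)\} \le \theta$ for
all distinct $\alpha, \beta, \gamma$;
\item for all $\beta, \gamma$, only finitely many $\alpha$ have
$d_\alpha(\beta,\gamma) > \theta$.
\end{enumerate}
Then there is a constant $C$ with the following property. Let
$R_\alpha \le \Stab(\alpha)$ be subgroups such that
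$f R_\alpha f^{-1} = R_{f\alpha}$ for all $f \in G$, and such that
$d_\alpha(\gamma, h\gamma) \ge C$ for all $\gamma \ne \alpha$ and all
nontrivial $h \in R_\alpha$. Then the group generated by the $R_\alpha$ is the
free product of a subfamily of them.
\end{theorem}

Take $\mathbb Y$ to be the set of isotopy classes of essential separating
curves on $\Sigma_2$; it is a single $G$-orbit. Each $\alpha \in \mathbb Y$
bounds two one-holed tori, and the curve graph of each is the Farey graph.
Distinct elements of $\mathbb Y$ intersect, so both tori of one overlap both
tori of the other. Using the subsurface projections $\pi_Z$ of \cite{MM},
define
\[
d_\alpha(\beta,\gamma) = \max_{\partial Z = \alpha}\,
\diam\big(\pi_Z(\beta) \cup \pi_Z(\gamma)\big).
\]
There is a constant $\theta$ such that if a curve projects more than $\theta$
from $\partial Z'$ in $Z$, where $Z$ and $Z'$ overlap, then it projects within
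$\theta$ of $\partial Z$ in $Z'$; and such that two given curves project more
than $\theta$ apart in only finitely many subsurfaces \cite{behrstock},
\cite[Section 5]{BBF}. These facts give (i) and (ii). Fix $C$ as in Theorem
\ref{theorem:CMM}, and apply Proposition \ref{proposition:pres} with $s = pq$
and $K \ge \max\{100, 4C\}$.

\para{Step 3: Genus $2$} Let $c_1, \dots, c_5$ be a chain on $\Sigma_2$. The
twists $T_i = T_{c_i}$ generate $G$. Let $\iota \in G$ be the image of the half
twist on six strands, so that $\iota T_i \iota^{-1} = T_{6-i}$. Let $Z$ be a
regular neighborhood of $c_1 \cup c_2$ and let $\alpha = \partial Z$. Then
$\iota$ exchanges the two sides of $\alpha$, and $\Stab(\alpha)$ is generated
by $\iota$ and the braid group $B_3 = \Mod(Z) = \langle T_1, T_2 \rangle$.

The group $B_3$ acts on the Farey graph of $Z$ through its central quotient
$\Lambda$. The center meets $U = [B_3, B_3]$ trivially, so $U$ maps
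isomorphically onto $[\Lambda, \Lambda]$. In this way we regard $\cR$ and $r_w$
as lying in $U$, and $L_w$ as a normal subgroup of $B_3$. Set
\[
\Gamma_w = \langle T_1 T_5,\ T_2 T_4,\ T_3,\ \cR,\ r_w \rangle .
\]
The elements $T_1T_5$ and $T_2T_4$ act on $U$ as $T_1$ and $T_2$ do, so
$L_w \le \Gamma_w$.

If $w = 1$, then $L_w = U$ contains $T_2 T_1^{-1}$. Lemma \ref{lemma:isolate},
applied with $a = c_3$, shows that $T_1, T_2 \in \Gamma_w$. Hence
$\Gamma_w = G$.

Suppose that $w \ne 1$. The groups $U$ and $\iota U \iota^{-1}$ generate their
direct product, and
\[
R_\alpha = L_w \times \iota L_w \iota^{-1}
\]
is normal in $\Stab(\alpha)$. Its conjugates therefore form an equivariant
family indexed by $\mathbb Y$. A nontrivial element of $R_\alpha$ is nontrivial
in one of the two factors, so by Proposition \ref{proposition:pres}(3) it moves
every vertex of one of the two Farey graphs a distance at least $C$. Theorem
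\ref{theorem:CMM} thus applies to the normal closure $\cN$ of $R_\alpha$ in
$G$. Since $G$ is transitive on $\mathbb Y$, the group $R_\alpha$ is a free
factor of $\cN$. A nontrivial free factor is its own normalizer, so
\begin{equation}\label{equation:stab}
\cN \cap \Stab(\alpha) = R_\alpha .
\end{equation}

Let $H \le G$ be the group of elements that commute with $\iota$ modulo $\cN$.
Each generator of $\Gamma_w$ either commutes with $\iota$ or lies in $\cN$, so
$\Gamma_w \le H$. If $u \in U \cap H$, then $u \cdot \iota u^{-1} \iota^{-1}$
lies in $\cN \cap \Stab(\alpha)$, and \eqref{equation:stab} gives $u \in L_w$.
Therefore $[G : \Gamma_w] \ge [U : L_w] = \infty$.

\para{Step 4: Free groups} Take $s = p$. Let $F_n$ have basis
$x, y, z_1, \dots, z_{n-2}$, and write $z = z_1$. Let $\rho: F_n \to F/N_w$ be
the surjection that kills the $z_j$. Define $\Gamma_w \le \Aut(F_n)$ to be the
group generated by the following automorphisms, each of which fixes the basis
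elements not mentioned:
\begin{itemize}
\item the Nielsen transvections that multiply a basis element by some $z_j$;
\item $z \mapsto z^{-1}$, $\ z \mapsto xzx^{-1}$, and $z \mapsto yzy^{-1}$;
\item $z \mapsto rz$ for $r \in \cR \cup \{r_w\}$.
\end{itemize}
Conjugating the third kind of generator by the second shows that $\Gamma_w$
contains $z \mapsto rz$ for all $r \in N_w$. If $w = 1$, it therefore contains
the transvections that multiply $z$ by $x$ or $y$, on either side. Their
commutators with generators of the first kind give all the remaining
transvections. Together with an inversion, these generate $\Aut(F_n)$.

In general $\Gamma_w$ lies in the stabilizer of the conjugacy class of $\rho$.
For $r \in F$, this stabilizer contains $z \mapsto rz$ only if $r \in N_w$, so
it has infinite index when $w \ne 1$. It also contains all inner automorphisms,
so the same dichotomy holds for the image of $\Gamma_w$ in $\Out(F_n)$. \qed

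\begin{remark}\label{remark:extensions}
The mapping class group of a finite-type surface of genus $g \ge 2$ surjects
onto $\Mod(\Sigma_g)$ with finitely generated kernel. The preimages of the
$\Gamma_w$ show that Theorem \ref{theorem:A} holds for it as well. For a fixed
finite-index subgroup $G' \le G$, Schreier's method computes boundedly many
generators of $\Gamma_w \cap G'$, so Theorem \ref{theorem:A} also holds for
$G'$.
\end{remark}

\section{Configurations of admissible curves}\label{section:config}

We return to the notation of Sections \ref{section:winding} and
\ref{section:mod}, and now assume that $g \ge 4$. Let $\T_N$ be the group
generated by the twists about all nonseparating $N$-admissible curves. By Lemma
\ref{lemma:TL} it is a normal subgroup of $G[\rho_N]$, and in particular it is
normalized by $\Gamma_*$. The aim of this section is to prove the following.

\begin{proposition}\label{proposition:twists}
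For every normal subgroup $N \le F$, we have $\chi^{-1}(N) \le \T_N$. If $F/N$
is perfect, then also $\Gamma_* \le \T_N$.
\end{proposition}

\subsection{A curve for each word}
Pushing the hole $b_3$ around $X^+$, and extending by the identity on $X^-$,
produces mapping classes of $\Sigma$. Fix a path in $X_0$ from the disk that
fills $b_3$ to the basepoint, and use it to choose two such pushes
$\mu_x, \mu_y$ along loops that represent $x$ and $y$. For $r \in F$, define
\[
v_r = r(\mu_x, \mu_y)(v).
\]
This curve lies in $S \setminus D^+$ and crosses $b_3$ exactly once, so it is
nonseparating. A word representing $T_{v_r}$ can be computed from $r$.

\begin{lemma}\label{lemma:vr}
The loop $\psi(v_r)$ is conjugate to $r^{\pm 1}$. If $\Gamma \le G$ is
normalized by $\Gamma_*$ and contains both $\ker \chi$ and $T_{v_r}$, then
$r \in N(\Gamma)$.
\end{lemma}

\begin{proof}
The first claim is proved as in Lemma \ref{lemma:push}, with $b_3$ and $v$ in
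place of $c$ and $d$.

The intersection $v_r \cap X^+$ is a single arc from $b_3$ to $b_0$, so its
complement in $X^+$ is connected. There is therefore a simple loop in $S$ that
travels from $D^+$ to $b_3$ without meeting $v_r$, encircles $b_3$, and
returns. It crosses $v_r$ exactly once. The push $\kappa$ along this loop lies
in $\ker \chi$, and it drags $v_r$ to a band sum of $v_r$ with $\partial D^+$.
So $v_r$ and $\kappa(v_r)$ bound an annulus in $S$ containing $D^+$, and
\[
T_{v_r} T_{\kappa(v_r)}^{-1} = T_{v_r}\, \kappa\, T_{v_r}^{-1} \kappa^{-1}
\in \Gamma
\]
is a push of $D^+$ along a loop freely homotopic to $v_r$. Its image under
$\chi$ is conjugate to $r^{\pm 1}$. Since $N(\Gamma)$ is normal, it contains
$r$.
\end{proof}

\subsection{Proof of Proposition \ref{proposition:twists}}\

\para{Step 1: The kernel of $\chi$} The group $\ker \chi$ is generated by $T_c$
and the $A$-conjugates of the inessential pushes. Up to a power of $T_c$, such
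a conjugate has the form $T_e T_{e'}^{-1}$, where $e$ and $e'$ miss $c$ and are
isotopic in $\Sigma'$ to one of $b_3, \dots, b_{g-1}, v$. These last curves are
nonseparating in $\Sigma'$ and have null-homotopic image in $X_0$. Hence $e$
and $e'$ are nonseparating in $\Sigma$ and $N$-admissible. So is $c$, and
therefore $\ker \chi \le \T_N$.

\para{Step 2: The remaining pushes} If $r \in N$, then $v_r$ is $N$-admissible.
Step 1 and Lemma \ref{lemma:vr} give $r \in N(\T_N)$. Together with Step 1,
this shows that $\chi^{-1}(N) \le \T_N$.

\para{Step 3: The bounding pair maps commute modulo $\T_N$} Let
$P \subset X$ be the pair of pants bounded by $b_3$, $c$ and $e_3$. Let
$\sigma \in G$ be the double of a half twist of $P$ that exchanges $b_3$ and
$c$. It is supported on the double of $P$, a torus with boundary
$e_3 \cup \bar e_3$ on which $\rho_N$ is trivial. The mapping class group of
this torus is generated by twists about nonseparating curves and about $e_3$
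and $\bar e_3$, all of which are nonseparating in $\Sigma$. Hence
$\sigma \in \T_N$.

The arcs $\alpha_1, \alpha_2, \alpha_3$ divide a neighborhood of $c$ into three
sectors. The half twist takes $\alpha_2$ to an arc that follows $\alpha_3$ from
$b_3$ toward $c$, passes $c$ on one side, and follows $\alpha_2$ to $b_2$.
Choose the sign of the half twist so that this arc passes through the sector
bounded by $\alpha_2$ and $\alpha_3$. It is then disjoint from
$b_1 \cup \alpha_1 \cup c$, and so $\sigma(e_2)$ is disjoint from $e_1$.
Therefore $\beta_1$ commutes with $\sigma \beta_2 \sigma^{-1}$, and the images
of $\beta_1$ and $\beta_2$ in $G[\rho_N]/\T_N$ commute.

\para{Step 4: Conclusion} Let $r \in N$. Since each $\bar u_i$ commutes with
$A$,
\[
r(\beta_1, \beta_2) = r(u_1, u_2)\, r(\bar u_1, \bar u_2).
\]
The first factor lies in $\T_N$ by Step 2. The second factor is its mirror
image. The reflection preserves $\psi$ and so normalizes $\T_N$, and hence the
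second factor lies in $\T_N$ as well. Thus the image of
$\langle \beta_1, \beta_2 \rangle$ in $G[\rho_N]/\T_N$ is a quotient of $F/N$.
It is abelian by Step 3, so it is trivial when $F/N$ is perfect. The other
generators of $\Gamma_*$ lie in $\T_N$ by definition or by Step 1. \qed

\section{Proof of Theorem \ref{theorem:B}}\label{section:proofB}

\para{Step 1: The fixed curves} Apply Proposition \ref{proposition:pres} with
$s = p$. The group $F/N_0$ is finitely generated and has no nontrivial finite
quotient, so it is perfect. By Proposition \ref{proposition:twists}, the group
$\T_{N_0}$ contains the generators of $\Gamma_*$ and the elements $r(u_1,u_2)$
for $r \in \cR$. Write each of these finitely many elements as a product of
twists about nonseparating $N_0$-admissible curves and their inverses. Let
$a_1, \dots, a_k$ be the curves that appear. Then
\[
\Gamma_* \le \Gamma_0 \le G[\rho_{N_0}], \qquad N(\Gamma_0) = N_0 .
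\]

\para{Step 2: The variable curve} Given $w$, let $a = v_{r_w}$ and
$\Gamma = \langle \Gamma_0, T_a \rangle$. By Proposition
\ref{proposition:main}(1) and Lemma \ref{lemma:vr}, the normal subgroup
$N(\Gamma)$ contains $r_w$, and hence contains $N_w$. The curve $a$ is
$N_w$-admissible, so $\Gamma \le G[\rho_{N_w}]$. Therefore $N(\Gamma) = N_w$.
By Propositions \ref{proposition:main} and \ref{proposition:pres}, we have
$\Gamma = G$ if $w = 1$ in $E$, and $\Gamma$ has infinite index otherwise. This
proves (1).

\para{Step 3: Quotients} Let $M$ be a normal subgroup of $G$ such that the
image of $A$ in $G/M$ is finite or solvable. The group $F/N(\Gamma_0 M)$ is a
quotient of that image, and also a quotient of $F/N_0$. Since $F/N_0$ is
perfect and has no nontrivial finite quotient, $N(\Gamma_0 M) = F$. By
Proposition \ref{proposition:main}(3), $\Gamma_0 M = G$.

This applies to every $M$ of finite index. The group $A$ fixes the class
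$[c] \in H_1(\Sigma; \Z)$ and acts trivially on
$[c]^\perp/\langle [c] \rangle = H_1(\Sigma'; \Z)$, so its image in
$\Sp_{2g}(\Z)$ is unipotent. The argument therefore also applies when $M$ is
the Torelli group or any term of its derived series. This proves (2). \qed

\end{document}
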